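\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{rmk}[defi]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Om}{\Omega}
\newcommand{\dOm}{\partial\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Lyapunov exponents and strong pseudoconvexity without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer two questions of Forn\ae ss and Wold. A bounded pseudoconvex domain with $\Cc^{2,\alpha}$ boundary whose squeezing function is close enough to $1$ near the boundary is strongly pseudoconvex. A bounded domain with $\Cc^2$ boundary which is biholomorphic to the ball, or to any bounded strongly pseudoconvex domain with $\Cc^2$ boundary, is strongly pseudoconvex.\\
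Both proofs read the shape of the boundary at a point from a sum of Lyapunov exponents along the normal ray.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this article is to decide whether a boundary point of a domain of $\C^n$ is strongly pseudoconvex by looking only at the complex geometry inside the domain.

\subsection{Context}

Let $\Om\subset\C^n$, $n\geqslant2$, be a bounded domain and $\B$ the unit ball. We want to compare two notions, one extrinsic and one intrinsic:
\begin{itemize}
\item a point of a $\Cc^2$ boundary is \emph{strongly pseudoconvex} if the Levi form is positive definite there, and $\Om$ is strongly pseudoconvex if all its boundary points are;
\item the \emph{squeezing function} $s_\Om(z)\in(0,1]$ is the supremum of the numbers $s$ for which some injective holomorphic map $f:\Om\to\B$ satisfies $f(z)=0$ and $s\B\subset f(\Om)$.
\end{itemize}

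The squeezing function is invariant under biholomorphisms. By \cite{DFW,DGZ}, it tends to $1$ at the boundary of every bounded strongly pseudoconvex domain with $\Cc^2$ boundary. Forn\ae ss and Wold \cite{FW} showed that the converse fails for $\Cc^2$ boundaries, and they raised the following questions (see also \cite[Questions 2 and 4]{Zim19}).
\begin{itemize}
\item[(A)] Let $\Om$ be bounded and pseudoconvex, with $\Cc^k$ boundary for some $k>2$. If $s_\Om$ tends to $1$ at the boundary, must $\Om$ be strongly pseudoconvex?
\item[(B)] Must a bounded domain with $\Cc^2$ boundary which is biholomorphic to $\B$ be strongly pseudoconvex?
\end{itemize}
Zimmer \cite[Question 3]{Zim19} asked (B) with $\B$ replaced by any bounded strongly pseudoconvex domain with $\Cc^2$ boundary. The closest results we know of are these:
\begin{itemize}
\item \cite{JK} The answer to (A) is yes for smooth domains of finite type in $\C^2$.
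\item \cite{Nik} It is yes at the $h$-extendible points of a smooth pseudoconvex boundary.
\item \cite{Zim18,Zim19} It is yes for convex domains with $\Cc^{2,\alpha}$ boundary. It is even enough that $s_\Om\geqslant1-\epsilon(n,\alpha)$ near the boundary.
\item \cite{Bell} The answer to the general form of (B) is yes when both boundaries are $\Cc^\infty$.
\item \cite{Zim19} It is also yes when $\Om$ is convex with $\Cc^{2,\alpha}$ boundary.
\end{itemize}
Each of these needs convexity or a $\Cc^\infty$ boundary.

\subsection{What is proved here}

We show that the answer to both questions is yes, with no further hypothesis. For (A) this is theorem \ref{thmA}, which holds point by point, only uses the values of $s_\Om$ on the inner normal, and has a gap $\epsilon(n,\alpha)$ independent of the domain. For (B), in the general form, this is theorem \ref{thmB}: \emph{strong pseudoconvexity is a biholomorphic invariant of bounded domains with $\Cc^2$ boundary.}

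The guiding idea comes from Hilbert geometry. Crampon \cite{Cra} proved that if the boundary of a convex set looks like the graph of $|x|^{\alpha}$ in some direction, then a geodesic ending at this point has the Lyapunov exponent $2/\alpha$. He also related the sum of the exponents to the volume of small sections near the endpoint. Zimmer \cite{Zim19} established a relation of the same kind for the Kobayashi metric of convex domains, and this is how he obtained the results quoted above.

Without convexity, we do not know that the normal ray is close to a geodesic, and the affine rescalings of $\Om$ need not have a useful limit. We therefore keep only the \emph{sum} of the exponents, which can be defined by an invariant volume, and we rescale a flow rather than the domain. This flow is the translation in the inward direction. Its time can be taken in a complex half-plane, and this makes its limits on the ball very rigid.

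\subsection{Contents}

Section 2 recalls the invariants that we use. In section 3 we define the volume exponent of a boundary point, and check that it is smaller than $n+1$ where a $\Cc^{2,\alpha}$ boundary has degenerate Levi form.

Sections 4 and 5 prove that the exponent is at least almost $n+1$ when $\Om$ looks like the ball along the normal ray. Question (A) is then settled in section 6.

For a $\Cc^2$ boundary, the exponent alone does not detect the Levi form. It does give H\"older continuity of a biholomorphism, and section 7 improves this by a reflection argument to settle (B).

\bigskip
\begin{center}
\emph{From now on, $\Om$ is a bounded pseudoconvex domain of $\C^n$, $n\geqslant2$,\\ with $\Cc^2$ boundary.}
\end{center}

\section{Invariant volume and ball charts}

\subsection{Notation and classical facts}

The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in its first variable. We write $\partial u(v)=\sum_j v_j\,\partial u/\partial z_j$, and $\Lv u(v,w)$ for the complex Hessian of $u$. The notation $A\lesssim B$ means $A\leqslant CB$ for a constant $C$.

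Let $\delta$ be the distance to $\dOm$; it is $\Cc^2$ up to the boundary on a collar. For $p\in\dOm$, let $\nu(p)$ be the inner unit normal and
$$p_t=p+t\nu(p).$$
Let $S_{p,t}$ be the linear map which multiplies $\nu(p)$ by $t$ and the complex tangent space at $p$ by $t^{1/2}$. Since $\Om$ satisfies a uniform interior ball condition, there is $c>0$ such that, for all $p$ and all small $t$,
\begin{equation}\label{ellipsoid}
p_t+cS_{p,t}(\B)\subset\Om.
\end{equation}

We use the following classical facts.
\begin{itemize}
\item (Oka) The functions $-\log\delta$ and $-\log\delta_Y$ are plurisubharmonic on $\Om$. Here $Y\neq0$, and $\delta_Y(z)$ is the largest $r$ such that $z+\lambda Y\in\Om$ for $|\lambda|<r$.
\item (Tautness, \cite{KR}) A locally uniform limit of holomorphic maps $\B\to\Om$ has its image in $\Om$ or in $\dOm$.
\item (Hopf) A negative subharmonic function, defined on the part of $\Om$ near a boundary point, is at most $-c\delta$ near this point, for some $c>0$.
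\item (Hardy--Littlewood) A $\Cc^1$ function on $\Om$ whose gradient is $O(\delta^{\kappa-1})$, $0<\kappa<1$, is $\kappa$-H\"older on $\overline\Om$.
\end{itemize}

\subsection{Ball charts}

The density of the \emph{Kobayashi--Eisenman volume} is
$$K_\Om(z)=\inf\{|\det G'(0)|^{-2}:\ G:\B\to\Om\text{ holomorphic},\ G(0)=z\}.$$
A holomorphic map $G:\Om_1\to\Om_2$ satisfies $|\det G'|^2K_{\Om_2}\circ G\leqslant K_{\Om_1}$, with equality for biholomorphisms. We have $K_\B(\zeta)=(1-|\zeta|^2)^{-(n+1)}$, and $K_\Om$ has a positive lower bound because $\Om$ is bounded.

The Kobayashi distance is normalized so that the ball of radius $R$ about $0$ in $\B$ is $\B_R=\{|\zeta|<\tanh R\}$.

\begin{defi}
An \emph{$R$-chart} at $z\in\Om$ is an injective holomorphic map $F:\B\to\Om$ with $F(0)=z$, whose image contains the open Kobayashi ball of radius $R$ about $z$. We denote by $h_\Om(z)$ the supremum of $\tanh R$ over all $R$ for which such a chart exists.
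\end{defi}

Up to normalization, $h_\Om$ is Fridman's invariant \cite{Fri}. As observed in \cite{NV},
\begin{equation}\label{hs}
h_\Om\geqslant s_\Om.
\end{equation}
Indeed, if $f$ and $s=\tanh R$ are as in the definition of $s_\Om(z)$, then $\zeta\mapsto f^{-1}(s\zeta)$ is an $R$-chart, because $f$ does not increase Kobayashi distances.

\begin{lemma}\label{chart}
Let $F$ be an $R$-chart at $z$. Every holomorphic $G:\B\to\Om$ with $G(0)=z$ satisfies $\|F'(0)^{-1}G'(0)\|\leqslant\coth R$. In particular,
$$K_\Om(z)\leqslant|\det F'(0)|^{-2}\leqslant(\coth R)^{2n}K_\Om(z).$$
If $R\geqslant1$ and $z=p_t$ with $t$ small, then $\|F'(0)^{-1}S_{p,t}\|\lesssim1$.
\end{lemma}

\begin{proof}
We have $G(\B_R)\subset F(\B)$, so the Schwarz lemma applies to $F^{-1}\circ G:\B_R\to\B$. The last assertion follows from (\ref{ellipsoid}).
\end{proof}

\section{The volume exponent and the shape of the boundary}

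\subsection{Motivation}

Consider the model domain $\{\re w>\sum_{j<n}|z_j|^{\alpha_j}\}$ and the point $p=0$. It is preserved by the dilations $(z_j,w)\mapsto(t^{1/\alpha_j}z_j,tw)$. The normal ray has unit speed in the parameter $\tau$ defined by $t=e^{-2\tau}$. Along it, the Kobayashi length of $\partial/\partial z_j$ grows like $e^{2\tau/\alpha_j}$, as in \cite{Cra}, and that of $\partial/\partial w$ like $e^{2\tau}$. The invariant volume records the sum of these exponents:
$$K(p_t)=Ct^{-\chi},\qquad\chi=2+\sum_{j<n}\frac2{\alpha_j}.$$
When the boundary is $\Cc^2$, all the $\alpha_j$ are at least $2$. So the sum is enough for our purpose, since $\chi=n+1$ forces every $\alpha_j$ to be $2$.

\subsection{Points where the Levi form degenerates}

\begin{defi}
The \emph{volume exponent} of $p\in\dOm$ is
$$\chi(p)=\liminf_{t\to0}\frac{\log K_\Om(p_t)}{\log(1/t)}.$$
\end{defi}

For $0<\alpha\leqslant1$, we say that $\dOm$ is $\Cc^{2,\alpha}$ \emph{at $p$} if some $\Cc^2$ defining function differs from its second Taylor polynomial at $p$ by $O(|z-p|^{2+\alpha})$.

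\begin{lemma}\label{shape}
Assume that $p$ is not strongly pseudoconvex. Then $K_\Om(p_t)=o(t^{-(n+1)})$. If moreover $\dOm$ is $\Cc^{2,\alpha}$ at $p$, then
$$\chi(p)\leqslant n+1-\frac{\alpha}{2+\alpha}.$$
\end{lemma}

\begin{proof}
Choose unitary coordinates $(z,w)\in\C^{n-1}\times\C$ in which $p_t=(0,t)$ and the Levi form is diagonal, with the $z_1$-axis in its kernel. Then subtract from $w$ a quadratic form in $z$, so as to remove the pluriharmonic quadratic terms in $z$ from the defining function. This change has Jacobian $1$ and fixes the points $p_t$. Near $0$, the domain now contains the set
$$\re w>C\Big(\sum_{1<j<n}|z_j|^2+|w|^2+|w||z|\Big)+E(|z|),$$
where $E(s)=o(s^2)$ in general, and $E(s)=O(s^{2+\alpha})$ in the second case. For a small $c>0$ and all small $t$, it therefore contains the polydisc
$$|w-t|<t/2,\qquad|z_1|<r(t),\qquad|z_j|<ct^{1/2}\quad(1<j<n).$$
We can take $r(t)=\Lambda t^{1/2}$ for any fixed $\Lambda$, and $r(t)=ct^{1/(2+\alpha)}$ in the second case. Thus $K_\Om(p_t)\lesssim t^{-n}r(t)^{-2}$, with a constant independent of $\Lambda$.
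\end{proof}

\section{Half-plane semigroups of the ball}

Let $\Hp=\{a\in\C:\re a>0\}$. A \emph{half-plane semigroup} is a holomorphic map $(\zeta,a)\mapsto\ph_a(\zeta)$ from $\B\times\Hp$ to $\B$ such that $\ph_a\circ\ph_b=\ph_{a+b}$. No continuity at $a=0$ is assumed. The example to keep in mind is $(z,w)\mapsto(z,w+a)$ in the model $\{\re w>|z|^2\}$ of the ball.

For a holomorphic map $\psi$ from a neighbourhood of $0$ to $\B$, let
$$J(\psi)=\frac{|\det\psi'(0)|^2}{(1-|\psi(0)|^2)^{n+1}}$$
be its Jacobian at $0$ for the invariant volume. A zero of $\psi$ is called \emph{simple} if $\psi'$ is invertible there. The next proposition says that a semigroup which is not too slow contracts volume at least as fast as the example.

\begin{prop}\label{ball}
There is $c_n>0$ such that every half-plane semigroup for which $\ph_2$ has no simple zero satisfies
$$J(\ph_M)\leqslant(1+c_nM)^{-(n+1)},\qquad M>0.$$
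\end{prop}

We see $\B$ as the set of positive lines for the form $[x,y]=x_0\bar y_0-\sum_{j\geqslant1}x_j\bar y_j$ on $\C^{n+1}$, the origin being the line of $e_0=(1,0)$. Let $\mathcal A$ be the cone of traceless matrices $A$ which are self-adjoint for this form and satisfy $[Ax,x]\geqslant0$ whenever $[x,x]=0$. We start with some linear algebra.

\begin{lemma}\label{cone}
Let $A\in\mathcal A$ and $\mu=[Ae_0,e_0]$. Then $\|A\|\leqslant C_n\mu$, and
$$[e^{tA}e_0,e^{tA}e_0]\geqslant1+\frac{2\mu t}{n+1},\qquad t\geqslant0.$$
\end{lemma}

\begin{proof}
Write $A=\left(\begin{smallmatrix}\mu&-b^*\\ b&-S\end{smallmatrix}\right)$, with $S$ Hermitian of trace $\mu$. On the unit sphere of $\C^n$, the function
$$\xi\mapsto[A(1,\xi),(1,\xi)]=\mu-2\re(b^*\xi)+\xi^*S\xi$$
is nonnegative, with mean $(1+1/n)\mu$. If it vanishes identically, then $b=0$ and $S=-\mu I$, so $A=0$. The $L^1$ norm of this function is thus a norm on the space of traceless self-adjoint matrices. This gives the first assertion.

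For the second one, add to $A$ a small positive multiple of $\mathrm{diag}(n,-1,\dots,-1)$. By continuity, we may then assume that $[Ax,x]>0$ for all nonzero null vectors. The function $[Ax,x]/[x,x]$ on $\B$ tends to $+\infty$ at the boundary, so it has a minimum, which is an eigenline of $A$. The form is negative definite on the orthogonal complement of this line. Hence $A$ has an orthogonal eigenbasis $f_0,\dots,f_n$, with $[f_0,f_0]=1$, $[f_j,f_j]=-1$ for $j\geqslant1$, and real eigenvalues $\lambda_0,\dots,\lambda_n$.

Testing on the null vector $f_0+f_j$ gives $\theta_j:=\lambda_0-\lambda_j\geqslant0$. Since the trace is zero, $\lambda_0=\sum_j\theta_j/(n+1)$. Write $e_0=\sum x_jf_j$, so that $|x_0|^2=1+\sum_{j\geqslant1}|x_j|^2$. Then
$$\mu=\lambda_0+\sum_{j\geqslant1}|x_j|^2\theta_j,\qquad[e^{tA}e_0,e^{tA}e_0]=e^{2t\lambda_0}\Big(1+\sum_{j\geqslant1}|x_j|^2(1-e^{-2t\theta_j})\Big).$$
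We conclude with $e^{2t\lambda_0}\geqslant1+2t\lambda_0$ and
$$e^{2t\lambda_0}(1-e^{-2t\theta_j})\geqslant e^{2t\theta_j/(n+1)}\big(1-e^{-2t\theta_j/(n+1)}\big)\geqslant\frac{2t\theta_j}{n+1}.$$
\end{proof}

\begin{proof}[Proof of proposition \ref{ball}]
We may assume $J(\ph_M)\neq0$, so that $\ph_M(\B)$ has nonempty interior. Let $s$ be real and let $g:\B\to\overline\B$ be any limit of maps $\ph_a$ with $a\to is$. Then $g\circ\ph_M=\ph_{M+is}$. This determines $g$, and the maximum principle shows that $g(\B)\subset\B$. Setting $\ph_{is}=g$, we obtain a continuous extension of the semigroup to $\overline\Hp$, with $\ph_0=\mathrm{id}$.

The maps $\ph_{is}$ form a one-parameter subgroup of $\mathrm{Aut}(\B)=\mathrm{PU}(1,n)$. So they are induced by $e^{isA}$ for some traceless self-adjoint $A$. For fixed $\zeta$, the function
$$a\mapsto(1,\ph_a(\zeta))\wedge e^{aA}(1,\zeta)$$
is holomorphic on $\Hp$, continuous on $\overline\Hp$ and zero on the imaginary axis. It is therefore zero, which means that $\ph_a$ is induced by $e^{aA}$ for all $a\in\Hp$. In particular $e^{tA}$ preserves the set of positive vectors for $t\geqslant0$, and so its closure. Differentiating at $t=0$ on null vectors, we get $A\in\mathcal A$.

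All zeros of the projective map $\ph_2$ are simple, so it has none in $\B$. Hence $e^{-2A}e_0$ is not a positive vector. This bounds $\|A\|$ from below in terms of $n$, and then $\mu$ too, by lemma \ref{cone}.

Finally, the projective map induced by $T\in\mathrm{SL}(n+1,\C)$ has complex Jacobian $(Te_0)_0^{-(n+1)}$ at the origin. So $J(\ph_M)=[e^{MA}e_0,e^{MA}e_0]^{-(n+1)}$, and lemma \ref{cone} gives the result.
\end{proof}

\section{The inward flow near the boundary}

We now produce half-plane semigroups by reading small translations of $\Om$ in ball charts. That rescaling at a boundary point creates a translation flow is a familiar feature of the scaling method \cite{Fra,BP}. Here there is no limit domain, and the images of the charts need not shrink to a point, because $\dOm$ may contain complex discs. We deal with this first.

\subsection{The normal direction along a holomorphic map}

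For complex submanifolds of smooth boundaries, statements of the following type go back to Bedford and Forn\ae ss \cite{BF}.

\begin{lemma}\label{conormal}
Let $F:\B\to\C^n$ be holomorphic with image in $\dOm$, and let $p=F(0)$. There are holomorphic maps $\omega:\B\to(\C^n)^*$ and $X:\B\to\C^n$ such that, for all $\zeta\in\B$,
\begin{itemize}
\item $\omega(\zeta)$ is a positive multiple of $\langle\cdot,\nu(F(\zeta))\rangle$, and $\omega(0)=\langle\cdot,\nu(p)\rangle$;
\item $\omega(\zeta)X(\zeta)=1$, and $X(0)=\nu(p)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho$ be a defining function and $\beta(\zeta)=\langle\cdot,\nu(F(\zeta))\rangle$, which is proportional to $\partial\rho(F(\zeta))$. We first work near a point of $\B$, and fix $Y\in\C^n$ such that $\beta Y\neq0$ there.

Since $\rho\circ F=0$, each vector $F'v$ is complex tangent and $\Lv\rho(F'v,F'v)=0$. The Levi form is semidefinite, so $\Lv\rho(W,F'v)=0$ for every complex tangent vector $W$. In other words, the $\db$-derivatives of $(\partial\rho)\circ F$ are proportional to $(\partial\rho)\circ F$. Hence $\beta/(\beta Y)$ is holomorphic.

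We claim that $\theta=\arg(\beta Y)$ is pluriharmonic. Take a closed disc in a complex line, so small that $\theta$ oscillates by less than $\pi/2$ on it. Let $b$ be holomorphic inside the disc, with $\im b$ having boundary values $-\theta$. Then $|\theta+\im b|<\pi/2$, so $e^bY$ points into $\Om$. As $s\to0^+$, we have locally uniformly
$$s^{-1}\delta_Y(F+se^bY)\longrightarrow e^{\re b}\cos(\theta+\im b).$$
By Oka's theorem, $-\log\cos(\theta+\im b)$ is subharmonic. It is nonnegative with zero boundary values, so it vanishes. Thus $\theta=-\im b$ is harmonic on the disc, and the claim follows.

Locally, write $\theta=\im g$ with $g$ holomorphic. Then $e^g\beta/(\beta Y)$ is a holomorphic positive multiple of $\beta$. Two such multiples differ by a locally constant factor, and $\B$ is simply connected, so we get a global $\omega$. Its components have no common zero, so Cartan's theorem B gives a holomorphic $X^0$ with $\omega X^0=1$. We take $X=\nu(p)+(1-\omega\nu(p))X^0$.
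\end{proof}

\subsection{Rescaling the flow}

Let $\Hp_R=\{|a-1|<\tanh R\,|a+1|\}$ be the disc of radius $R$ about $1$ in $\Hp$.

\begin{lemma}\label{blowup}
Let $M\geqslant2$ and $R\geqslant3$ be such that $M\in\Hp_{R-2}$. Let $z_k=p^k+t_k\nu_k$, where $p^k\in\dOm$, $\nu_k=\nu(p^k)$ and $t_k\to0^+$. Assume that each $z_k$ has an $R$-chart $F_k$. Then there is a holomorphic map $\ph:\B_{R-2}\times\Hp_{R-2}\to\B$ such that
\begin{enumerate}
\item[(i)] $|\ph_1(0)|\leqslant1/2$;
\item[(ii)] $\ph_a(\ph_b(\zeta))=\ph_{a+b}(\zeta)$ whenever both sides are defined;
\item[(iii)] $\ph_2$ has no simple zero;
\item[(iv)] $\displaystyle\liminf_{k\to\infty}\frac{K_\Om(z_k+Mt_k\nu_k)}{K_\Om(z_k)}\leqslant(\coth R)^{2n}J(\ph_M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass to subsequences freely. So $p^k\to p$ and $F_k\to F$, where $F(0)=p$. By tautness, $F(\B)\subset\dOm$. Take $\omega$ and $X$ from lemma \ref{conormal}, and set $X_k=X+\nu_k-\nu(p)$. A defining function decreases in the directions which point strictly into $\Om$. Hence, for large $k$,
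\begin{equation}\label{inward}
F_k(\zeta)+t_kY\in\Om
\end{equation}
on any given compact subset of $\{(\zeta,Y)\in\B\times\C^n:\re\omega(\zeta)Y>0\}$.

\medskip
\emph{Construction of $\ph$ and proof of (i).} For large $k$, the map $a\mapsto z_k+at_k\nu_k$ sends the disc $\{|a|<0.9|a+2|\}$ into $\Om$, because this disc is relatively compact in $\{\re a>-1\}$. Therefore the Kobayashi distance from $z_k$ to $z_k+t_k\nu_k$ is less than $1/2$. Moreover
$$\gamma_k(a)=F_k^{-1}(z_k+at_k\nu_k)$$
is defined on $\{|a|<0.8|a+2|\}$. As $\gamma_k(0)=0$, the Schwarz lemma gives $|\gamma_k(1)|\leqslant1/2$. We can assume that $\gamma_k$ converges to a holomorphic map $\gamma$ with values in $\B$.

By (\ref{inward}), the map $G_k(\zeta,a)=F_k(\zeta)+t_kaX_k(\zeta)$ sends any given $\B_L\times\Hp_L$ into $\Om$ for large $k$. Choose $L$ so large that $\B_{R-2}\times\Hp_{R-2}$ lies within distance $R-3/2$ of $(0,1)$ for the Kobayashi distance of $\B_L\times\Hp_L$. Since $G_k(0,1)=z_k+t_k\nu_k$, the set $G_k(\B_{R-2}\times\Hp_{R-2})$ lies within distance $R-1$ of $z_k$. So we can define
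$$\ph^k=F_k^{-1}\circ G_k:\B_{R-2}\times\Hp_{R-2}\to\B.$$
Let $\ph$ be a limit of these maps. We have $\ph_1(0)=\gamma(1)$. This gives (i) and shows that $\ph$ has its values in $\B$.

\medskip
\emph{Invariance of $\omega$.} In the limit, $F\circ\ph_a=F$ and $F\circ\gamma=p$. So $\omega(\ph_a(\zeta))$ is a positive multiple of $\omega(\zeta)$. The factor is holomorphic in $(\zeta,a)$, hence constant. For the same reason $\omega\circ\gamma$ is constant. Since $\gamma(0)=0$ and $\gamma(1)=\ph_1(0)$, the factor is $1$:
\begin{equation}\label{invariance}
\omega\circ\ph_a=\omega,\qquad\omega\circ\gamma=\omega(0).
\end{equation}

\emph{Proof of (ii).} Put
$$Y_k=(a+b)X_k(\zeta),\qquad Y_k'=bX_k(\zeta)+aX_k(\ph_b^k(\zeta)).$$
By (\ref{invariance}), the form $\omega(\zeta)$ takes the value $a+b$ on the limits of both sequences. By (\ref{inward}), the map
$$\lambda\mapsto F_k(\zeta)+t_k\big(Y_k+\lambda(Y_k'-Y_k)\big)$$
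then sends any given disc of $\C$ into $\Om$ for large $k$. Applying this to much larger discs, we see that it eventually sends any given disc within distance $1$ of $G_k(\zeta,a+b)$, hence into $F_k(\B)$. After composing with $F_k^{-1}$, every limit is a bounded entire map, so it is constant. The values at $\lambda=0$ and $\lambda=1$ are $\ph^k_{a+b}(\zeta)$ and $\ph_a^k(\ph_b^k(\zeta))$, which proves (ii).

\medskip
\emph{Proof of (iii).} If $\zeta$ were a simple zero of $\ph_2$, there would be zeros $\zeta_k\to\zeta$ of $\ph_2^k$. Then
$$F_k(\zeta_k)=p^k+t_k\big(\nu_k-2X_k(\zeta_k)\big).$$
By (\ref{invariance}), $\omega(\zeta)=\omega(0)$, so $\langle\nu_k-2X_k(\zeta_k),\nu_k\rangle\to-1$. The point $F_k(\zeta_k)$ would lie outside $\Om$ for large $k$, which is absurd.

\medskip
\emph{Proof of (iv).} By lemma \ref{chart}, the matrices $W_k=t_kF_k'(0)^{-1}$ are $O(t_k^{1/2})$ on the complex tangent space at $p^k$. Also, $W_k\nu_k=\gamma_k'(0)$. So $W_k$ converges to the map $Y\mapsto(\omega(0)Y)\,\gamma'(0)$, which has rank at most one, and
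$$\frac{\det\big(F_k'(0)+Mt_kX'(0)\big)}{\det F_k'(0)}=\det\big(I+MX'(0)W_k\big)\longrightarrow1+M\,\omega(0)X'(0)\gamma'(0).$$
This limit is $1$, because $\omega(0)X(\gamma(a))=1$ for all $a$ by (\ref{invariance}).

Let $\xi_k=\ph_M^k(0)$. We have $F_k(\xi_k)=z_k+Mt_k\nu_k$ and
$$F_k'(\xi_k)(\ph_M^k)'(0)=F_k'(0)+Mt_kX'(0).$$
Hence
$$K_\Om(z_k+Mt_k\nu_k)\leqslant K_\B(\xi_k)|\det F_k'(\xi_k)|^{-2}=(1+o(1))J(\ph_M^k)|\det F_k'(0)|^{-2},$$
and lemma \ref{chart} ends the proof.
\end{proof}

\subsection{Growth of the volume}

\begin{thm}\label{growth}
For every $\eta\in(0,1)$ there is $R=R(n,\eta)\geqslant3$ with the following property. Let $\Om\subset\C^n$ be a bounded pseudoconvex domain with $\Cc^2$ boundary and let $E\subset\dOm$. Assume that, for some $t_0>0$, the point $p_t$ has an $R$-chart whenever $p\in E$ and $0<t<t_0$. Then
$$K_\Om(p_t)\gtrsim t^{-(n+1)+\eta}$$
for small $t$, uniformly in $p\in E$. In particular $\chi\geqslant n+1-\eta$ on $E$.
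\end{thm}

\begin{proof}
Choose $M\geqslant2$ so large that
$$(1+c_nM)^{-(n+1)}<q:=(1+M)^{-(n+1)+\eta}.$$
We claim that some $R\geqslant3$ has the following property: for every $\Om$ there is $t_1>0$ such that
\begin{equation}\label{step}
K_\Om(p_{(1+M)t})\leqslant q\,K_\Om(p_t)
\end{equation}
whenever $p\in\dOm$, $t<t_1$ and $p_t$ has an $R$-chart.

If not, for every large integer $R$ we find a domain and a sequence $z_k$ as in lemma \ref{blowup} along which (\ref{step}) fails. The lemma provides maps $\ph^{(R)}$ which satisfy (i), (ii), (iii) and $J(\ph_M^{(R)})\geqslant q(\tanh R)^{2n}$. As $R\to\infty$, a subsequence converges on $\B\times\Hp$. By (i) and (ii), the limit $\ph$ is a half-plane semigroup. Simple zeros persist under small perturbations, so $\ph_2$ has none. Finally $J(\ph_M)\geqslant q$, which contradicts proposition \ref{ball}. The claim is proved.

We can take $t_1\leqslant t_0$. For $p\in E$ and $t<t_1$, let $j$ be the first integer such that $(1+M)^jt\geqslant t_1$. Applying (\ref{step}) $j$ times gives
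$$K_\Om(p_t)\geqslant q^{-j}\inf_\Om K_\Om\geqslant(t_1/t)^{n+1-\eta}\inf_\Om K_\Om.$$
\end{proof}

\section{The squeezing function}

Comparing the two bounds on $\chi(p)$ answers question (A).

\begin{thm}\label{thmA}
For $n\geqslant2$ and $0<\alpha\leqslant1$, there is $\epsilon=\epsilon(n,\alpha)>0$ with the following property. Let $\Om\subset\C^n$ be a bounded pseudoconvex domain with $\Cc^2$ boundary, and assume that $\dOm$ is $\Cc^{2,\alpha}$ at $p$. If
$$\liminf_{t\to0}s_\Om(p_t)>1-\epsilon,$$
or more generally if $\liminf_{t\to0}h_\Om(p_t)>1-\epsilon$, then $p$ is strongly pseudoconvex.
\end{thm}

\begin{proof}
Take $\eta=\alpha/4<\alpha/(2+\alpha)$ and $\epsilon=1-\tanh R(n,\eta)$. By (\ref{hs}) and theorem \ref{growth}, $\chi(p)\geqslant n+1-\eta$. We conclude with lemma \ref{shape}.
\end{proof}

With the result of \cite{DFW,DGZ} recalled in the introduction, we get a characterization.

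\begin{corollary}
For a bounded pseudoconvex domain $\Om\subset\C^n$ with $\Cc^{2,\alpha}$ boundary, the following are equivalent:
\begin{itemize}
\item $\Om$ is strongly pseudoconvex;
\item $s_\Om(z)\to1$ as $z\to\dOm$;
\item $\liminf_{z\to\dOm}s_\Om(z)>1-\epsilon(n,\alpha)$.
\end{itemize}
\end{corollary}

\begin{rmk}
The example of \cite{FW} shows that $\alpha>0$ is needed. In this example, theorem \ref{growth} and (\ref{ellipsoid}) still give $\chi\equiv n+1$. The degeneracy of the Levi form appears only in a subpolynomial factor of $K_\Om(p_t)$. For question (B), we have to rule out such a factor.
\end{rmk}

\section{Biholomorphic invariance of strong pseudoconvexity}

\begin{thm}\label{thmB}
Let $\Om$ and $D$ be bounded domains of $\C^n$ with $\Cc^2$ boundary. If they are biholomorphic and $D$ is strongly pseudoconvex, then $\Om$ is strongly pseudoconvex.
\end{thm}

Such an $\Om$ is Stein, hence pseudoconvex. Let $\Psi:\Om\to D$ be a biholomorphism and $\Phi=\Psi^{-1}$. Fix a $\Cc^2$ defining function $r$ of $D$ which is strictly plurisubharmonic near $\overline D$. Put $d=-r$; on $D$ this is comparable to the distance to $\partial D$. We will show that $d\circ\Psi\lesssim\delta$ and $|\det\Psi'|\gtrsim1$.

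\subsection{H\"older continuity}

We first recall two standard estimates.

\begin{lemma}\label{strong}
Every holomorphic $G:\B\to D$ satisfies $\|G'(0)\|\lesssim d(G(0))^{1/2}$. Moreover $K_D\gtrsim d^{-(n+1)}$.
\end{lemma}

\begin{proof}
Let $\zeta=G(0)$. For a unit vector $v$, we take means over the circle $\{\lambda v:|\lambda|=1/2\}$. The function $r-c|\cdot-\zeta|^2$ is plurisubharmonic for a small $c>0$. So the mean of $|G-\zeta|^2$ is $O(d(\zeta))$, which gives the first estimate.

By Taylor's formula,
$$2\re\partial r(\zeta)(G-\zeta)\leqslant d(\zeta)+C|G-\zeta|^2.$$
The left side is harmonic with mean zero, so the mean of its modulus is $O(d(\zeta))$. Hence $|\partial r(\zeta)G'(0)v|\lesssim d(\zeta)$. Together, these bounds give $|\det G'(0)|^2\lesssim d(\zeta)^{n+1}$.
\end{proof}

The volume exponent enters through the next lemma.

\begin{lemma}\label{holder}
The maps $\Phi$ and $\Psi$ extend to inverse homeomorphisms of the closures, and $\Phi$ is $\frac14$-H\"older. For $\zeta=\Psi(z)$ we have
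$$\delta(z)\lesssim d(\zeta),\qquad\|\Psi'(z)\|\lesssim\delta(z)^{-7/12}\lesssim d(\zeta)^{-7/10}.$$
\end{lemma}

\begin{proof}
Hopf's lemma for $r\circ\Psi$ gives $\delta(z)\lesssim d(\zeta)$.

By \cite{DFW,DGZ}, the function $s_\Om=s_D\circ\Psi$ tends to $1$ at $\dOm$. So theorem \ref{growth} applies with $E=\dOm$ and $\eta=1/2$. Let $F$ be an $R$-chart at $z=p_t$, where $t=\delta(z)$ is small. By lemma \ref{chart}, the matrix $T=F'(0)^{-1}S_{p,t}$ is bounded, and
$$|\det T|^2\geqslant K_\Om(z)\,t^{n+1}\gtrsim t^{1/2}.$$
Thus $\|T^{-1}\|\lesssim t^{-1/4}$, and $F'(0)=S_{p,t}T^{-1}$ has norm $O(t^{1/4})$. Apply lemma \ref{chart} again, to the restriction of $\Phi$ to a ball of radius $c\,d(\zeta)$ about $\zeta$. We get
$$\|\Phi'(\zeta)\|\lesssim\delta(z)^{1/4}/d(\zeta)\lesssim d(\zeta)^{-3/4}.$$
So $\Phi$ is $\frac14$-H\"older on $\overline D$.

We next use the local form of the construction of Diederich and Forn\ae ss \cite{DF}. Near $\dOm$, Oka's theorem gives $\Lv(-\delta)(v,v)\geqslant0$ when $\partial\delta(v)=0$. Hence $\Lv(-\delta)(v,v)\geqslant-C|\partial\delta(v)||v|$ for every $v$. Fix $p\in\dOm$ and put
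$$u=-\tfrac56\log\delta+A|z-p|^2,\qquad m=|\partial\delta(v)|/\delta.$$
For $|z-p|<1/A$ we have
$$\Lv u(v,v)\geqslant\tfrac56m^2-Cm|v|+A|v|^2,\qquad|\partial u(v)|\leqslant\tfrac56m+|v|.$$
If $A$ is large, then $\Lv u(v,v)\geqslant|\partial u(v)|^2$, so $-e^{-u}$ is plurisubharmonic on the part of $\Om$ near $p$. Since $\Phi$ is continuous on $\overline D$, Hopf's lemma applies to $-e^{-u}\circ\Phi$ near each point of $\partial D$ sent to $p$. By compactness, $d(\zeta)\lesssim\delta(z)^{5/6}$.

Lemma \ref{strong} now gives
$$\|\Psi'(z)\|\lesssim d(\zeta)^{1/2}/\delta(z)\lesssim\delta(z)^{-7/12}\lesssim d(\zeta)^{-7/10}.$$
In particular $\Psi$ extends continuously too, and the two extensions are inverse to each other.
\end{proof}

\subsection{Reflection}

For a constant vector $V\in\C^n$, we transport the corresponding translation flow to $D$, and take the normal component of its generator:
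$$X_V(\zeta)=\Psi'(\Phi(\zeta))V,\qquad f_V=\partial r(X_V).$$
Put $\beta=7/10$. The vector field $X_V$ is holomorphic, so lemma \ref{holder} and Cauchy's estimates give
\begin{equation}\label{apriori}
|X_V|\lesssim d^{-\beta},\qquad\|X_V'\|\lesssim d^{-1-\beta}.
\end{equation}

The next proof is in the spirit of the reflection arguments of \cite{Lem,PK}. Since $\Psi'$ is not known to have boundary values, we obtain the boundary condition from difference quotients.

\begin{prop}\label{reflection}
For every $V\in\C^n$, the function $f_V$ is bounded and $\frac1{16}$-H\"older on $D$.
\end{prop}

\begin{proof}
It is enough to work near a point $q\in\partial D$. By linearity we may assume that $\langle V,\nu(\Phi(q))\rangle=1$, since such vectors span $\C^n$. Let $Q(v)=\sum_{j,l}v_jv_l\,\frac{\partial^2r}{\partial\zeta_j\partial\zeta_l}(q)$. By Taylor's formula and strict plurisubharmonicity,
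\begin{equation}\label{levi}
\re\Big(\partial r(\xi)(\zeta-\xi)+\tfrac12Q(\zeta-\xi)\Big)\leqslant0
\end{equation}
for all $\xi\in\partial D$ and $\zeta\in D$ close to $q$.

\medskip
\emph{Half-discs attached to $\partial D$.} In unitary coordinates centered at $q$, write $D$ locally as $\{\im\zeta_n>\psi(\zeta',\re\zeta_n)\}$, where $\psi$ is $\Cc^2$ and $d\psi(0)=0$. Let $\Delta$ be a small disc about $0$ in the plane of $\lambda=x+iy$, with upper half $\Delta^+$ and real diameter $I$. For $\xi\in\partial D$ close to $q$, put
$$\gamma(x)=\big(\xi',\ \re\xi_n+x+i\psi(\xi',\re\xi_n+x)\big),\qquad\sigma(\lambda)=\sigma_\xi(\lambda)=\gamma(x)+iy\gamma'(x).$$
The map $\sigma$ is $\Cc^1$ with bounded derivative. It sends $I$ to $\partial D$ and $\Delta^+$ to $D$, the function $d\circ\sigma$ is comparable to $y$, and $\db\sigma=\frac i2y\gamma''(x)=O(y)$. These bounds are uniform in $\xi$.

By lemma \ref{holder}, the function $\theta(x)=\arg\langle V,\nu(\Phi(\gamma(x)))\rangle$ is well defined and $\frac14$-H\"older on $\overline I$. Privalov's theorem on conjugate functions gives a holomorphic function $b$ on $\Delta^+$, bounded and $\frac14$-H\"older up to the boundary uniformly in $\xi$, such that $\im b=\theta$ on $\overline I$. Thus
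\begin{equation}\label{positive}
\langle e^{-b(x)}V,\nu(\Phi(\gamma(x)))\rangle>0,\qquad x\in\overline I.
\end{equation}
Set $g=e^{-b}f_V\circ\sigma$. By (\ref{apriori}) and $\db\sigma=O(y)$, we have, uniformly in $\xi$,
\begin{equation}\label{gbound}
|g|+|\db g|\lesssim y^{-\beta}.
\end{equation}

\emph{The boundary value of $g$ is real.} Fix $a\in\Hp$ and let $Y(\lambda)=ae^{-b(\lambda)}V$. For small $t>0$, define
$$W_t(\zeta,Y)=\frac{\Psi(\Phi(\zeta)+tY)-\zeta}{t},\qquad Z_t(\lambda)=W_t(\sigma(\lambda),Y(\lambda)),$$
$$g_t=\partial r(\sigma)Z_t+\frac t2Q(Z_t).$$
There are $c>0$ and $t_0=t_0(a)>0$ such that $\Phi(\zeta)+sY(\lambda)\in\Om$ and
$$\delta(\Phi(\zeta)+sY(\lambda))\geqslant\tfrac12\delta(\Phi(\zeta))$$
whenever $\lambda\in\Delta^+$, $|\zeta-\sigma(\lambda)|\leqslant cy$ and $0\leqslant s\leqslant t_0$. Indeed, when $y$ is small, (\ref{positive}) shows that $Y(\lambda)$ points strictly into $\Om$, so $\delta$ increases along the segment. When $y$ is not small, $\Phi(\zeta)$ stays in a compact subset of $\Om$.

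For these $\zeta$ and $t\leqslant t_0$, lemma \ref{holder} gives $|W_t(\zeta,Y(\lambda))|\lesssim y^{-\beta}$. Since $tW_t$ is bounded, the same estimate holds for $tQ(W_t)$. The derivatives of both with respect to $\zeta$ at $\sigma(\lambda)$ are then $O(y^{-1-\beta})$. As $Y$ is holomorphic and $\db\sigma=O(y)$, we get
$$|g_t|+|\db g_t|\lesssim y^{-\beta},$$
uniformly in $t$. When $t\to0$, we have $g_t\to ag$ and $\db g_t\to a\db g$ pointwise on $\Delta^+$.

Each $g_t$ is continuous up to $I$. For $x\in I$ and small $t$, the point $\Psi(\Phi(\gamma(x))+tY(x))$ lies in $D$ and is uniformly close to $\gamma(x)$. So (\ref{levi}) gives $\re g_t\leqslant0$ on $I$.

For a test function $\vartheta$ on $\Delta$, let
$$\Lambda(\vartheta)=2i\iint_{\Delta^+}\db(\vartheta g)\,dx\,dy.$$
Since $\beta<1$, Stokes' formula and dominated convergence yield
$$a\Lambda(\vartheta)=\lim_{t\to0}\int_I\vartheta g_t\,dx.$$
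So $\Lambda(\vartheta)$ depends only on $\vartheta|_I$, and $\re(a\Lambda(\vartheta))\leqslant0$ if $\vartheta\geqslant0$. This holds for every $a\in\Hp$. Letting $a\to\pm i$, we see that $\Lambda(\vartheta)$ is real for $\vartheta\geqslant0$, hence for all real $\vartheta$.

\medskip
\emph{Conclusion.} Extend $g$ to $\Delta$ by $g(\bar\lambda)=\overline{g(\lambda)}$. Because $\Lambda$ is real, the boundary terms of the two half-discs cancel. So the distribution $\db g$ on $\Delta$ is given by the pointwise derivative, and (\ref{gbound}) holds with $|y|$ in place of $y$. The measure $|y|^{-\beta}dx\,dy$ gives mass $O(s^{2-\beta})$ to every disc of radius $s$. The Cauchy--Pompeiu formula, applied to $g$ times a cutoff, then shows that $g$ is bounded and $(1-\beta)$-H\"older on $\frac12\Delta$. Therefore $f_V\circ\sigma_\xi=e^bg$ is bounded and $\frac14$-H\"older on $\frac12\Delta^+$, uniformly in $\xi$.

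The map $(\xi,y)\mapsto\sigma_\xi(iy)$ gives $\Cc^1$ coordinates on $\overline D$ near $q$, so $f_V$ is bounded there. Take two points at a small distance $s$, and increase the coordinate $y$ of each by $s^{1/4}$. This changes the values of $f_V$ by $O(s^{1/16})$. The new points are at distance $O(s)$, and $|\nabla f_V|\lesssim d^{-2}$ by (\ref{apriori}). So the new values differ by $O(s^{1/2})$.
\end{proof}

\subsection{The Jacobian}

The Levi form of $D$ allows us to recover the whole of $X_V$ from its normal component.

\begin{lemma}\label{divergence}
For every $V\in\C^n$, we have $|\tr X_V'|\lesssim d^{-1+1/32}$.
\end{lemma}

\begin{proof}
Write $X=X_V$, $f=f_V$ and $\kappa=1/16$. Let $N(s)$ be the maximum of $|X|$ on $\{d\geqslant s\}$. By the maximum principle, it is attained on $\{d=s\}$.

Let $d(\zeta)=s$ be small and let $v$ be a unit vector with $\partial r(\zeta)v=0$. For a small $c>0$, the disc $\{\zeta+\lambda v:|\lambda|\leqslant\ell\}$ with $\ell=cs^{1/2}$ lies in $\{d\geqslant s/2\}$. On this disc,
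$$\partial r(\zeta+\lambda v)=\partial r(\zeta)+\lambda P+\bar\lambda\,\Lv r_\zeta(\cdot,v)+o(\ell),$$
where $P$ is a linear form independent of $\lambda$. The error is uniform in $\zeta$ and $v$, because the second derivatives of $r$ are uniformly continuous. Apply this to $X(\zeta+\lambda v)$, multiply by $\lambda$ and take the mean over $|\lambda|=\ell$. The holomorphic terms have mean zero, and the mean of $\lambda f(\zeta+\lambda v)$ is $O(\ell^{1+\kappa})$ by proposition \ref{reflection}. So
$$\ell^2\,\Lv r_\zeta(X(\zeta),v)=O(\ell^{1+\kappa})+o(\ell^2)N(s/2).$$
Moreover $\partial r(\zeta)X(\zeta)=f(\zeta)$ is bounded, and the Levi form is positive definite. Hence, for all small $s$,
$$N(s)\leqslant Cs^{(\kappa-1)/2}+\tfrac14N(s/2).$$
We iterate this inequality. The remainder $4^{-j}N(2^{-j}s)$ tends to $0$ by (\ref{apriori}), so
$$N(s)\lesssim s^{(\kappa-1)/2}.$$

We now compute the trace in an orthonormal basis made of $n-1$ vectors $v$ as above and one vector $w$. Cauchy's estimate on the discs above gives $|X'(\zeta)v|\lesssim s^{\kappa/2-1}$. On a disc $|\lambda|\leqslant cs$, the holomorphic function $\partial r(\zeta)X(\zeta+\lambda w)$ differs from $f(\zeta+\lambda w)$ by $O(sN(s/2))$, hence from $f(\zeta)$ by $O(s^\kappa)$. So $|\partial r(\zeta)X'(\zeta)w|\lesssim s^{\kappa-1}$. Since $\partial r(\zeta)$ is a multiple of $\langle\cdot,w\rangle$ with norm bounded below, this controls the last diagonal entry.
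\end{proof}

\begin{proof}[Proof of theorem \ref{thmB}]
For every $V\in\C^n$, the chain rule and the symmetry of second derivatives give
$$\partial(r\circ\Psi)(V)=f_V\circ\Psi,\qquad\partial\big(\log|\det\Psi'|^2\big)(V)=(\tr X_V')\circ\Psi.$$
By proposition \ref{reflection}, the function $r\circ\Psi$ has bounded gradient. It vanishes on $\dOm$, so $d\circ\Psi\lesssim\delta$.

By lemmas \ref{holder} and \ref{divergence}, the gradient of $\log|\det\Psi'|^2$ is $O(\delta^{-1+1/32})$. This is integrable along the normals, so $|\det\Psi'|\gtrsim1$.

With lemma \ref{strong}, we obtain
$$K_\Om=|\det\Psi'|^2K_D\circ\Psi\gtrsim\delta^{-(n+1)}.$$
By the first assertion of lemma \ref{shape}, every point of $\dOm$ is strongly pseudoconvex.
\end{proof}

\begin{thebibliography}{DFW14}

\bibitem[Bel81]{Bell}
S.~Bell. Biholomorphic mappings and the $\bar\partial$-problem. \emph{Ann. of Math.}, 114:103--113, 1981.

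\bibitem[BF81]{BF}
E.~Bedford and J.~E. Forn\ae ss. Complex manifolds in pseudoconvex boundaries. \emph{Duke Math. J.}, 48:279--288, 1981.

\bibitem[BP94]{BP}
E.~Bedford and S.~Pinchuk. Convex domains with noncompact groups of automorphisms. \emph{Mat. Sb.}, 185:3--26, 1994.

\bibitem[Cra11]{Cra}
M.~Crampon. Lyapunov exponents in Hilbert geometry. arXiv:1105.6275, 2011.

\bibitem[DF77]{DF}
K.~Diederich and J.~E. Forn\ae ss. Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions. \emph{Invent. Math.}, 39:129--141, 1977.

\bibitem[DFW14]{DFW}
K.~Diederich, J.~E. Forn\ae ss, and E.~F. Wold. Exposing points on the boundary of a strictly pseudoconvex or a locally convexifiable domain of finite 1-type. \emph{J. Geom. Anal.}, 24:2124--2134, 2014.

\bibitem[DGZ16]{DGZ}
F.~Deng, Q.~Guan, and L.~Zhang. Properties of squeezing functions and global transformations of bounded domains. \emph{Trans. Amer. Math. Soc.}, 368:2679--2696, 2016.

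\bibitem[Fra89]{Fra}
S.~Frankel. Complex geometry of convex domains that cover varieties. \emph{Acta Math.}, 163:109--149, 1989.

\bibitem[Fri83]{Fri}
B.~L. Fridman. Biholomorphic invariants of a hyperbolic manifold and some applications. \emph{Trans. Amer. Math. Soc.}, 276:685--698, 1983.

\bibitem[FW18]{FW}
J.~E. Forn\ae ss and E.~F. Wold. A non-strictly pseudoconvex domain for which the squeezing function tends to 1 towards the boundary. \emph{Pacific J. Math.}, 297:79--86, 2018.

\bibitem[JK18]{JK}
S.~Joo and K.-T. Kim. On boundary points at which the squeezing function tends to one. \emph{J. Geom. Anal.}, 28:2456--2465, 2018.

\bibitem[KR81]{KR}
N.~Kerzman and J.-P. Rosay. Fonctions plurisousharmoniques d'exhaustion born\'ees et domaines taut. \emph{Math. Ann.}, 257:171--184, 1981.

\bibitem[Lem81]{Lem}
L.~Lempert. La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule. \emph{Bull. Soc. Math. France}, 109:427--474, 1981.

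\bibitem[Nik18]{Nik}
N.~Nikolov. Behavior of the squeezing function near h-extendible boundary points. \emph{Proc. Amer. Math. Soc.}, 146:3455--3457, 2018.

\bibitem[NV20]{NV}
N.~Nikolov and K.~Verma. On the squeezing function and Fridman invariants. \emph{J. Geom. Anal.}, 30:1218--1225, 2020.

\bibitem[PK87]{PK}
S.~I. Pinchuk and S.~V. Khasanov. Asymptotically holomorphic functions and their applications. \emph{Mat. Sb.}, 134:546--555, 1987.

\bibitem[Zim18]{Zim18}
A.~Zimmer. A gap theorem for the complex geometry of convex domains. \emph{Trans. Amer. Math. Soc.}, 370:7489--7509, 2018.

\bibitem[Zim19]{Zim19}
A.~Zimmer. Characterizing strong pseudoconvexity, obstructions to biholomorphisms, and Lyapunov exponents. \emph{Math. Ann.}, 374:1811--1844, 2019. Numbering as in arXiv:1703.01511.

\end{thebibliography}

\end{document}
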